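\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\xc}{\operatorname{xc}}
\newcommand{\xcr}{\operatorname{xc}_{\mathrm{psd}}}
\newcommand{\xcc}{\operatorname{xc}^{\mathbb C}_{\mathrm{psd}}}
\newcommand{\rankn}{\operatorname{rank}_{+}}

\title{The extension complexity of polytopes\\ of fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goucha and Gouveia proved that a $d$-polytope with $m$ vertices or $m$ facets has complex semidefinite extension complexity at most $m-\lfloor (m-1)/(d+1)\rfloor$. We replace this linear bound by $O_d(m^{1-\varepsilon_d})$, with $\varepsilon_d>0$ for every $d$, and we do so using only polyhedral lifts. For polygons we obtain $O(\sqrt m)$, which improves Shitov's $O(m^{2/3})$ and is the optimal order for such lifts. We also show that for polyhedral lifts $\varepsilon_d$ can be no larger than $O(1/\sqrt d)$. This disproves the conjecture of Kwan, Sauermann and Zhao that the square root bound holds in every fixed dimension.
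\end{abstract}

\section{Introduction}

This paper is about the following question: knowing only the dimension of a polytope and its numbers of vertices and facets, how economically can we write it as a projection? There are three common ways of measuring the cost.

\begin{definition}
The \emph{extension complexity} $\xc(P)$ of a polytope $P$ is the least $r$ such that $P$ is an affine image of an affine slice of $\RR^r_+$. Replacing $\RR^r_+$ by the cone of real or of complex positive semidefinite $r\times r$ matrices gives the \emph{real} and \emph{complex semidefinite extension complexities}, $\xcr(P)$ and $\xcc(P)$.
\end{definition}

If $P$ has $v$ vertices and $f$ facets, and $m=\min\{v,f\}$, then
\begin{equation}\label{eq:chain}
\xcc(P)\le \xcr(P)\le \xc(P)\le m .
\end{equation}
The gap in the last inequality depends on more than the combinatorial type.

\begin{example}\label{ex:polygons}
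A regular $n$-gon has extension complexity $O(\log n)$. An $n$-gon whose vertex coordinates are algebraically independent has extension complexity at least $\sqrt{2n}$. Both facts can be found in \cite{FRT}.
\end{example}

General upper bounds have been studied mostly in the plane. There one has $\xc(P)\le\lceil 6m/7\rceil$ by \cite{PP,Sh1} and $\xcr(P)\le4\lceil m/6\rceil$ by \cite{GRT}. The best asymptotic bound was Shitov's $\xc(P)\le147\,m^{2/3}$ \cite{Sh2}. Kwan, Sauermann and Zhao \cite{KSZ} reached the order $\sqrt v$ for polygons inscribed in a circle and for two models of random polytopes, and tentatively conjectured that $\xc(P)=O_d(\sqrt v)$ for all $d$-polytopes. They also found polytopes with at most $n$ vertices and extension complexity $n^{1-o(1)}$, in a dimension $n^{o(1)}$ that grows with $n$. A bound valid for all $d$-polytopes was derived by Goucha and Gouveia \cite{GG} from their study of the phaseless rank:
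\begin{equation}\label{eq:GG}
\xcc(P)\le m-\left\lfloor\frac{m-1}{d+1}\right\rfloor .
\end{equation}
For $d\ge3$ we know of no earlier bound of order $o(m)$ for any of the three complexities.

After collecting some standard facts in Section 2, we prove in Section 3 that every polygon has $\xc(P)=O(\sqrt m)$. In Section 4 we prove that $\xc(P)=O_d(m^{1-\varepsilon_d})$ in every dimension, which by \eqref{eq:chain} improves \eqref{eq:GG} by a power of $m$. Section 5 shows that no exponent below one works for $\xc$ in all dimensions: in dimension $k(k+3)/2$ there are explicit polytopes with arbitrarily many vertices and $\xc(P)>v^{1-90/k}$. Section 6 puts these results together and lists what they leave open.

\section{Notation and basic facts}

The \emph{nonnegative rank} $\rankn(A)$ of a nonnegative matrix is the least number of nonnegative vectors whose conic hull contains every column of $A$. We call these vectors \emph{generators} and think of them as functions on the set of rows. A function given on some of the rows is extended by zero. The \emph{slack matrix} $S_P$ of a $d$-polytope $P$, with $d\ge1$, has a row for each vertex and a column for each facet inequality, and records the slack of the inequality at the vertex. It has rank $d+1$.

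\begin{proposition}[\cite{Y}]\label{prop:yan}
We have $\xc(P)=\rankn(S_P)$.
\end{proposition}

The nonnegative rank is invariant under transposition and does not increase when we pass to a submatrix. It is subadditive when the rows, or the columns, are divided into groups. Finally, the matrices of a given size with $\rankn(A)\le r$ form a closed set. Indeed, if each generator is scaled to have sum one, the coefficients are bounded by the column sums of $A$, and compactness applies.

Both of our upper bounds follow a plan that goes back to Shitov \cite{Sh2} and to Kwan, Sauermann and Zhao \cite{KSZ}. One forms blocks of rows and lets a single generator serve many blocks. Using it on one block creates an error on the others. If this error is linear and small enough, it can be corrected with a few extra generators per block. As in \cite{Sh2}, we only do this for a well-behaved part of the matrix, and then repeat on what is left. What is new is how that part is chosen and how the errors are controlled.

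\section{Polygons}

We will work with smooth curves and pass to polygons at the end. Fix a smooth $F:\RR\to\RR$ with $F''>0$. The slack of the point $(x,F(x))$ with respect to the tangent at $a$ is
$$f_a(x)=F(x)-F(a)-F'(a)(x-a)=\int_J|x-y|\,F''(y)\,dy,$$
where $J$ is the interval between $a$ and $x$. It vanishes only if $x=a$, and it grows when either of $a,x$ moves away from the other.

Intervals will be compact and of positive length. For an interval $I$, let $\xi(I)$ be its length, let $\eta(I)=\int_IF''$ and let $\zeta(I)=\xi(I)\eta(I)$. The integral formula gives
\begin{equation}\label{eq:rect}
f_a(x)\le\zeta(J),\qquad f_a(x)\ge\xi(K)\,\eta(K'),
\end{equation}
the latter whenever $K,K'\subseteq J$ and $K$ lies between $x$ and $K'$. We start with an uncrossing inequality.

\begin{lemma}\label{lem:uncross}
If $a,b,x,y$ are distinct and the pairs $\{a,y\}$ and $\{b,x\}$ interlace, then $f_a(x)f_b(y)<f_a(y)f_b(x)$.
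\end{lemma}
\begin{proof}
By symmetry assume $a<b$, and let $R=f_a/f_b$. On $(a,b)$ it increases strictly from $0$ to $\infty$. For $\lambda>0$, the function $f_a-\lambda f_b$ is strictly convex, strictly concave, or affine and nonconstant, so it has at most two zeros. One of them is in $(a,b)$, and hence $R$ is injective outside $[a,b]$. Since $R$ tends to $0$ at $a$ and to $\infty$ at $b$, it decreases strictly on $(-\infty,a)$, where $R<1$, and on $(b,\infty)$, where $R>1$. Interlacing means that
$$y<x<a,\qquad a<x<y<b,\qquad b<y<x\qquad\text{or}\qquad x<a<b<y,$$
and in each case $R(x)<R(y)$.
\end{proof}

The next lemma is the main step. Its proof applies the Erd\H{o}s--Szekeres theorem only to sequences of bounded length, which is why only a constant factor is lost. Let $N=4^8+1$.

\begin{lemma}\label{lem:select}
Among any $t\ge N$ disjoint intervals there are $I_1,\dots,I_g$, with $g\ge t/(16N)$, such that
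$$\prod_{j=1}^g f_{a_j}(x_j)\le\prod_{j=1}^g f_{a_{\sigma(j)}}(x_j)$$
for all $a_j,x_j\in I_j$ and every permutation $\sigma$.
\end{lemma}
\begin{proof}
Form $\lfloor t/N\rfloor$ disjoint runs of $N$ consecutive intervals. A sequence of $s^2+1$ numbers has a weakly monotone subsequence of length $s+1$ \cite{ES}. Using this three times, we find in each run five intervals along which each of $\xi$, $\eta$ and $\zeta$ is weakly monotone. There are eight patterns of directions. Keep the quintuples with the most frequent pattern and select the middle interval of each. The other four are its left and right \emph{companions}.

We may assume that $a_j\ne x_j$ for all $j$ and that $\sigma$ minimizes the right-hand side. By Lemma \ref{lem:uncross}, no two of the pairs $\{a_{\sigma(j)},x_j\}$, which we call chords, interlace. It is enough to prove the inequality for each cycle of $\sigma$ of length $q\ge2$. Renumber the intervals of that cycle as $I_1<\dots<I_q$, and write $\{a_j,x_j\}=\{z_j<z_j'\}$.

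Of these $2q$ points, those enclosed by a chord are matched among themselves, so their number is even. Hence every chord joins a primed point to an unprimed one. If it joins $z_i$ to $z'_j$ with $i\le j$, then $\{i,\dots,j\}$ is invariant under the cycle, so $(i,j)=(1,q)$. If it joins $z_i'$ to $z_j$ with $i<j$, then $\{i+1,\dots,j-1\}$ is invariant, so $j=i+1$. The $q$ chords are therefore $\{z_1,z_q'\}$ and $\{z_j',z_{j+1}\}$ for $j<q$. Each joins an $a$ to an $x$, so either $a_j<x_j$ for all $j$, or $x_j<a_j$ for all $j$. Reflecting the line only changes the common pattern, so we may assume the former.

Put $J_j=[a_j,x_j]$, $u_j=f_{a_j}(x_j)$, $v_j=f_{a_{j+1}}(x_j)$ and $v=f_{a_1}(x_q)$. We must show that
$$u_1\cdots u_q\le v\,v_1\cdots v_{q-1}.$$
By \eqref{eq:rect}, we have $u_j\le\zeta(J_j)\le\zeta(I_j)$, and $v_j\ge\xi(K)\eta(K')$ for any intervals $K<K'$ between $I_j$ and $I_{j+1}$. Also, $v$ is at least as large as each of $u_1$, $u_q$ and $\xi(J_q)\eta(J_1)$.

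Suppose first that in our pattern $\xi$ increases and $\eta$ decreases. Take for $K$ a right companion of $I_j$ and for $K'$ a left companion of $I_{j+1}$. Then $v_j\ge\xi(J_j)\eta(J_{j+1})$, so $v\,v_1\cdots v_{q-1}\ge\prod_j\zeta(J_j)$, as required.

Otherwise $\xi$ decreases or $\eta$ increases. In both cases $\xi(K)\eta(K')\ge\min\{\zeta(K),\zeta(K')\}$ for $K<K'$ in the same quintuple. If $\zeta$ increases, the two right companions of $I_j$ give $v_j\ge u_j$, and we finish with $v\ge u_q$. If $\zeta$ decreases, the two left companions of $I_{j+1}$ give $v_j\ge u_{j+1}$, and we finish with $v\ge u_1$.
\end{proof}

This inequality is a form of cyclic monotonicity, and the usual construction of a potential (see \cite{R}) turns it into a choice of weights.

\begin{corollary}\label{cor:weights}
For these intervals and any $a_j\in I_j$, there are $w_j>0$ such that $w_jf_{a_j}\le w_if_{a_i}$ on $I_j$, for all $i$ and $j$.
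\end{corollary}
\begin{proof}
For $i\ne j$, let $m_{ij}\in(0,\infty)$ be the maximum of $f_{a_j}/f_{a_i}$ on $I_j$. The product of the $m_{ij}$ along any directed cycle is at most one. To see this, apply Lemma \ref{lem:select} with $x_j$ the relevant maximizer for $j$ on the cycle, and any $x_j\neq a_j$ for the other indices, which $\sigma$ fixes. So we can define $w_i$ as the largest product along a walk starting at $i$, the empty walk included. Then $w_i\ge m_{ij}w_j$.
\end{proof}

\begin{theorem}\label{thm:polygon}
There is an absolute constant $C$ such that $\xc(P)\le C\sqrt n$ for every convex $n$-gon $P$.
\end{theorem}
\begin{proof}
We first show that a matrix $(f_a(x))_{x\in X,\,a\in A}$, with $X,A\subset\RR$ finite and $|A|=n$, has nonnegative rank $O(\sqrt n)$, uniformly in $F$ and $X$.

Suppose that $t=\lfloor\sqrt n\rfloor\ge N$. Take $t$ disjoint intervals, each containing $t$ elements of $A$, and select $I_1,\dots,I_g$ by Lemma \ref{lem:select}. Let $a_{j,1},\dots,a_{j,t}$ be the elements of $A$ in $I_j$. For each $s$, let $w_{j,s}$ be the weights that Corollary \ref{cor:weights} gives for $a_{1,s},\dots,a_{g,s}$. Define a generator $G_s$ to be $w_{j,s}f_{a_{j,s}}$ on each $I_j$ and zero elsewhere.

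Cover the rest of $X$ by at most $g+1$ intervals whose interiors avoid the $I_j$, and assign each point of $X$ to one interval containing it, giving preference to the $I_j$. The graph of $F$ over an interval $[u,v]$ lies in the triangle spanned by its two endpoints and the point $o=(o_1,o_2)$ where the tangents at $u$ and $v$ meet. For each of our intervals, we take as generators the three barycentric coordinates of this triangle, restricted to the points assigned to it.

Regard $f_a$ as the affine function $(x,y)\mapsto y-F(a)-F'(a)(x-a)$ on the plane. The derivative of $f_a(o)$ in $a$ is $F''(a)(a-o_1)$, and $f_u(o)=f_v(o)=0$. Hence $f_a(o)\le0$ for $a\in[u,v]$, and $f_a(o)\ge0$ for $a\notin(u,v)$. Now consider $w_{i,s}f_{a_{i,s}}-G_s$. It vanishes on $I_i$. On the points assigned to any other interval it is given by an affine function. That function is nonnegative at $o$, by what we just saw, and at the other two vertices of the triangle, by the choice of weights. So it is a nonnegative combination of barycentric coordinates.

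We have generated $gt\ge n/(64N)$ columns with $t+3(2g+1)\le10\sqrt n$ generators. Remove these columns and repeat until fewer than $N^2$ are left. The costs are bounded by a geometric series, so the total is $O(\sqrt n)$.

Now rotate $P$ so that no edge is vertical. Its lower boundary is part of the graph of a convex piecewise linear function $F_0$ on $\RR$. The slacks of the lower vertices with respect to the lower edges have the form $f_a(x)$ for $F_0$, with $a$ the abscissa of the midpoint of an edge. Mollifying $F_0$ and adding $\epsilon x^2$ exhibits this matrix as a limit of matrices of the kind just treated, so it has nonnegative rank $O(\sqrt n)$. Every other vertex is a convex combination of the leftmost and rightmost vertices plus a nonnegative multiple of $(0,1)$. The slacks of those vertices with respect to the lower edges therefore have nonnegative rank at most $3$. The upper edges are treated in the same way, and Proposition \ref{prop:yan} concludes the proof.
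\end{proof}

\section{Polytopes of arbitrary dimension}

In higher dimension the vertices have no natural order, and we have to create one. Fix $D\ge2$. For a finite $X\subset\RR^D$, let $r(X)$ be the least number of nonnegative functions on $X$ whose conic hull contains the restriction of every linear form that is nonnegative on $X$. Clearly $r(X)\le|X|$, and $r$ is subadditive over disjoint unions. We say that $X$ is in \emph{general position} if any $D$ of its elements are linearly independent.

\subsection{Stretched families}

\begin{definition}
Disjoint nonempty finite sets $X_1,\dots,X_t\subset\RR^D$, together with a basis $x_1,\dots,x_D$ of linear forms that are positive on their union, form a \emph{stretched family} if the ratios $\rho_k=x_{k+1}/x_k$ satisfy
$$\rho_k(p')\ge4D^4\rho_k(p)\qquad\text{for } 1\le k<D,\ p\in X_i,\ p'\in X_j,\ i<j.$$
\end{definition}

When the parts are single points, the existence of such families is essentially a theorem of P\'or \cite{Por}; see also \cite{BLN}. We need a positive fraction version, in the spirit of \cite{BV}, and include a full proof.

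\begin{lemma}\label{lem:ramsey}
For each $t\ge2$ there are $n_0$ and $c\in(0,1)$, depending only on $D$ and $t$, such that every set $X$ of $n\ge n_0$ vectors in general position contains a stretched family of $t$ parts, each of size at least $cn$.
\end{lemma}
\begin{proof}
Order $X$ arbitrarily and write determinants with brackets. Call an increasing sequence \emph{good} if its increasing $D$-tuples all have determinants of the same sign, and
\begin{equation}\label{eq:cross}
\frac{[A,a,p',B]\,[A,p,b,B]}{[A,a,p,B]\,[A,p',b,B]}\ge2
\end{equation}
for each $1\le k<D$ and each subsequence $(A,a,p,p',b,B)$ with $|A|=k-1$ and $|B|=D-1-k$.

Let $L\ge D+3$. By Ramsey's theorem there is $n_0$ such that any $n_0$ of the vectors include $L$ on which the sign is constant and, for each $k$, \eqref{eq:cross} holds either always or never. To exclude the second option, take a subsequence $(A,u_1,\dots,u_5,B)$. Modulo the span of $A$ and $B$, the $u_i$ are plane vectors whose increasing pairs have the same orientation. After positive rescaling and a change of basis they become $(1,s_i)$ with $s_1<\dots<s_5$, and the left side of \eqref{eq:cross} is a cross-ratio. It is at least $(s_4-s_2)/(s_4-s_3)$ for the first four vectors and at least $(s_4-s_2)/(s_3-s_2)$ for the last four. One of these is at least $2$. So any $n_0$ of the vectors contain a good sequence of length $L$, and $X$ contains at least $\binom nL/\binom{n_0}L\ge cn^L$ such sequences, for a suitable $c$.

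Suppose a good sequence begins with $a_1,\dots,a_{D-1}$ and ends with $b_1,\dots,b_{D-1}$. Set
$$x_k(p)=\pm[a_1,\dots,a_{k-1},p,b_k,\dots,b_{D-1}],$$
using the common sign of the determinants. These forms are a basis, since $x_k(a_j)=0$ for $j<k$, $x_k(a_k)\ne0$ for $k<D$, and $x_D\ne0$. They are positive on the middle terms of the sequence. By \eqref{eq:cross}, each $\rho_k$ at least doubles from one middle term to the next.

Choose $s$ with $2^s\ge4D^4$ and let $L=2(D-1)+t+(t-1)(s+1)$. Mark $t$ of the middle positions, leaving $s+1$ unmarked ones between consecutive marks. Some choice of the unmarked terms can be completed to a good sequence in at least $cn^t$ ways. This choice fixes the forms $x_k$. Let $X_i$ consist of the vectors that occur at the $i$-th mark in some completion. Then $\prod_i|X_i|\ge cn^t$, so every $|X_i|\ge cn$. The fixed terms between the marks guarantee the required growth of the ratios.
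\end{proof}

Given a stretched family and a nonzero form $\ell=\sum_k\ell_kx_k$, put $\mu_\ell=\max_k|\ell_k|x_k$. We say that $X_i$ is \emph{tame} for $\ell$ if there is $k$ with $\ell_k>0$ and
$$\sum_{j\ne k}|\ell_j|x_j\le\frac{\ell_kx_k}{2D}\quad\text{on }X_i,$$
and \emph{wild} otherwise. We have $\ell\le D\mu_\ell$ on all parts, and $\mu_\ell\le2\ell$ on the tame ones.

\begin{lemma}\label{lem:wild}
If $\ell\neq0$ is nonnegative on all the parts, then at most $D^2$ of them are wild.
\end{lemma}
\begin{proof}
Let $j<k$ with $\ell_j\ell_k\ne0$. The ratio $|\ell_k|x_k/(|\ell_j|x_j)$ grows by a factor of at least $4D^4$ from each part to the next. So, with at most one exception, it is at most $1/(2D^2)$ throughout a part or at least $2D^2$ throughout it. On a part that is exceptional for no pair, one term $|\ell_k|x_k$ is at least $2D^2$ times each of the others. Its coefficient is positive because $\ell\ge0$, so the part is tame.
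\end{proof}

The following lemma plays the role of Corollary \ref{cor:weights}. It asks nothing of the shape of the functions involved, and this will allow us to iterate it.

\begin{lemma}\label{lem:merge}
Let $g_i$ be a nonzero nonnegative function on $X_i$, for each part of a stretched family. There are at most $D^2$ functions $\sum_iw_ig_i$, with all $w_i>0$, that have the following property. Whenever $\alpha>0$ and $\alpha g_i\le\mu_\ell$ on $X_i$ for some $i$ and $\ell$, a positive multiple of one of them equals $\alpha g_i$ on $X_i$ and is at most $\mu_\ell$ on every part.
\end{lemma}
\begin{proof}
For vectors with positive coordinates, write $p\preceq p'$ if $\rho_k(p)\le\rho_k(p')$ for all $k$, and $p\prec p'$ if all these inequalities are strict. If $p\preceq p'$, then $x_k(p')/x_k(p)$ is nondecreasing in $k$. It follows that the least index $\iota(p)$ attaining the maximum in $\mu_\ell(p)$ satisfies $\iota(p)\le\iota(p')$.

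Choose vectors $y_0\prec X_1\prec y_1\prec\dots\prec X_t\prec y_t$. The \emph{type} of $\ell$ at $i$ is $(\iota(y_{i-1}),\iota(y_i))$. If the type is $(a,b)$ and $y_{i-1}\preceq p\preceq y_i$, then $a\le\iota(p)\le b$, and therefore
\begin{equation}\label{eq:type}
\mu_\ell(p)\le\mu_\ell(y_{i-1})\frac{x_b(p)}{x_b(y_{i-1})},\qquad
\mu_\ell(p)\le\mu_\ell(y_i)\frac{x_a(p)}{x_a(y_i)}.
\end{equation}

We build one function for each $a\le b$. Let $L_i$ be the set of forms of type $(a,b)$ at $i$ such that $g_i\le\mu_\ell$ on $X_i$. It contains all large multiples of $x_a/x_a(y_{i-1})+x_b/x_b(y_{i-1})$. Put
$$A_i=\inf_{\ell\in L_i}\mu_\ell(y_{i-1}),\qquad B_i=\inf_{\ell\in L_i}\mu_\ell(y_i).$$
These are positive by \eqref{eq:type}, since $g_i\ne0$. We can thus successively choose positive numbers $w_i$ and $m_i$ with $m_{i-1}=w_iA_i$ and $m_i=w_iB_i$. Taking infima in \eqref{eq:type}, we get for $p\in X_j$ that
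$$w_jg_j(p)\le m_{j-1}\frac{x_b(p)}{x_b(y_{j-1})},\qquad w_jg_j(p)\le m_j\frac{x_a(p)}{x_a(y_j)}.$$
Doing the same with $p=y_j$ and $p=y_{j-1}$ shows that $m_j/x_b(y_j)$ is nonincreasing in $j$ and that $m_j/x_a(y_j)$ is nondecreasing.

Now let $\ell\in L_i$ and $p\in X_j$. For $j>i$ and $j<i$, respectively, we obtain
$$w_jg_j(p)\le m_i\frac{x_b(p)}{x_b(y_i)}\le w_i|\ell_b|x_b(p),\qquad
w_jg_j(p)\le m_{i-1}\frac{x_a(p)}{x_a(y_{i-1})}\le w_i|\ell_a|x_a(p).$$
Hence $w_i^{-1}\sum_jw_jg_j\le\mu_\ell$ on every part. This is the claim for $\alpha=1$, and the general case follows by applying it to $\ell/\alpha$.
\end{proof}

\subsection{Trees}

A single stretched family saves a constant factor. To save a power we nest them. Fix $t=2^\nu$, with $\nu$ so large that
\begin{equation}\label{eq:t}
2^{D+2}D^6K\le t,\qquad\text{where } K=D^2(2\nu+1)^{D^2}.
\end{equation}
A \emph{tree of height $0$} is a nonempty finite set, called a leaf. A \emph{tree of height $h$} is the union of a stretched family of $t$ trees of height $h-1$. It has $t^h$ leaves, and each leaf lies in $h$ nested parts, one at each level. A leaf is \emph{critical} for $\ell$ if all these parts are wild in their respective families. By Lemma \ref{lem:wild}, a nonzero form that is nonnegative on the tree has at most $D^{2h}$ critical leaves.

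\begin{lemma}\label{lem:tree}
Let $X$ be a tree of height $h$, with a nonzero nonnegative function $f_Y$ on each leaf $Y$. There are at most $K^h$ nonzero nonnegative combinations of the $f_Y$ with the following property. If $\ell\ne0$ is nonnegative on $X$, the leaf $Y$ is critical, and $\alpha f_Y\le\ell$ on $Y$ with $\alpha>0$, then a positive multiple of one of them
\begin{enumerate}
\item[(i)] equals $\alpha f_Y$ on $Y$;
\item[(ii)] vanishes on all other critical leaves;
\item[(iii)] is at most $(2D)^h\ell$ on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h=0$ take $f_Y$. For $h\ge1$, list the functions given by induction on the part $X_i$ as $g_{i,s}$, $1\le s\le K^{h-1}$, with repetitions if needed. For each $s$ apply Lemma \ref{lem:merge} to $g_{1,s},\dots,g_{t,s}$. Label the parts by $\{0,1\}^\nu$, and restrict each resulting function to each subcube of parts defined by fixing at most $D^2$ bits. This yields at most $K^h$ functions.

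Let $Y\subseteq X_i$ be as in the statement. By induction, some $\beta g_{i,s}$ satisfies (i) and (ii) within $X_i$ and is at most $(2D)^{h-1}\ell\le(2D)^{h-1}D\mu_\ell$ there. Lemma \ref{lem:merge}, applied to the form $(2D)^{h-1}D\ell$, extends it to a function that is at most $(2D)^{h-1}D\mu_\ell$ on $X$. This is at most $(2D)^h\ell$ on the tame parts. By Lemma \ref{lem:wild}, one of our subcubes contains $X_i$ and no other wild part. The restriction to it satisfies (i)--(iii).
\end{proof}

\begin{proposition}\label{prop:tree}
Let $X$ be a tree of height $h$ in general position whose leaves all have $2^h\ge D$ elements. Then $r(X)\le Ch^22^{-h}|X|$, where $C$ depends only on $D$.
\end{proposition}
\begin{proof}
We use two kinds of generators.

The forms that are nonnegative on a leaf $Y$ make up a pointed cone with at most $\binom{2^h}{D-1}\le2^{Dh}$ extreme rays. List forms spanning these rays as $f_{Y,s}$, $1\le s\le2^{Dh}$, allowing repetitions, and apply Lemma \ref{lem:tree} for each $s$. Let $Q$ be a prime between $Q_0=4D^2\nu h(2D^3)^h$ and $2Q_0$. Assign to the $2^{\nu h}$ leaves distinct polynomials $\pi_Y$ over $\mathbb F_Q$ of degree less than $\nu h$. For $u,v\in\mathbb F_Q$, let $H_{u,v}$ be the union of the leaves with $\pi_Y(u)=v$. The generators of the first kind are the restrictions of the functions from Lemma \ref{lem:tree} to the sets $H_{u,v}$. By \eqref{eq:t}, their number is at most $2^{Dh}K^hQ^2=O(h^2t^h)$.

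Next, let $Y$ be a leaf and let $x$ be one of the $Dh$ basis forms of the stretched families above it. Among the vectors $p/x(p)$, $p\in Y$, choose $q_1,\dots,q_D$ with the largest absolute determinant, and let $c_1,\dots,c_D$ be the dual basis. Cramer's rule gives $|c_j|\le x$ on $Y$. The functions $x\pm c_j$ on $Y$ are the generators of the second kind, and there are at most $2D^2ht^h$ in all. If $e$ is a linear form with $|e|\le x/D$ on $Y$, then
\begin{equation}\label{eq:absorb}
x+e=\sum_{j=1}^D\Big(\frac xD+e(q_j)\,c_j\Big)
\end{equation}
is a nonnegative combination of them on $Y$, because $|e(q_j)|\le1/D$.

Since $|X|=2^ht^h$, it remains to generate a given nonzero form $\ell$ that is nonnegative on $X$. On each critical leaf $Y$, use Carath\'eodory's theorem to write $\ell$ as a sum of at most $D$ terms $\alpha f_{Y,s}$ with $\alpha>0$. For each term take the function provided by Lemma \ref{lem:tree}, and average its restrictions to $H_{u,\pi_Y(u)}$ over $u\in\mathbb F_Q$. The averaging changes nothing on $Y$. On any other leaf it multiplies the function by a constant that is at most $\nu h/Q$, since distinct polynomials agree at fewer than $\nu h$ points.

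Let $G$ be the sum of all these averages. It is a nonnegative combination of generators of the first kind, and it equals $\ell$ on every critical leaf. On a leaf that is not critical, $G$ is linear and
$$0\le G\le D\cdot D^{2h}\cdot\frac{\nu h}{Q}\,(2D)^h\ell\le\frac{\ell}{4D}.$$
Such a leaf lies in a tame part, so $|\ell-cx|\le cx/(2D)$ on it for some $c>0$ and one of its $Dh$ forms $x$. In particular $\ell\le2cx$, and so $|\ell-G-cx|\le cx/D$. By \eqref{eq:absorb}, $\ell-G$ is a nonnegative combination of generators of the second kind.
\end{proof}

\begin{theorem}\label{thm:upper}
For every $D\ge2$ there are $C$ and $\varepsilon>0$ such that every nonnegative matrix $A$ of rank $D$, with $n$ rows and any number of columns, has $\rankn(A)\le Cn^{1-\varepsilon}$.
\end{theorem}
\begin{proof}
Write $A_{ij}=\ell_j(p_i)$, where $p_1,\dots,p_n$ span $\RR^D$. The cone generated by the $p_i$ has nonempty interior, and all the $\ell_j$ are nonnegative on it. We can therefore approximate the $p_i$ by vectors of this cone in general position. By closedness, it suffices to bound $r(X)$ for a set $X$ of $n$ vectors in general position, with $n$ large.

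Let $R=2n_0/c$, with $n_0$ and $c$ from Lemma \ref{lem:ramsey}. Applying that lemma at $h$ successive levels and then discarding vectors, we see that any $R^h$ or more elements of $X$ contain a tree as in Proposition \ref{prop:tree}. Take the largest $h$ with $(2R)^h\le n$, and remove such trees from $X$ until fewer than $R^h$ vectors remain. Then
$$r(X)\le R^h+Ch^22^{-h}n\le(1+Ch^2)\,2^{-h}n,$$
which is $O(n^{1-\varepsilon})$ for every $\varepsilon<1/\log_2(2R)$.
\end{proof}

\section{Lower bounds}

In view of Theorem \ref{thm:polygon}, one might hope that the exponent in Theorem \ref{thm:upper} can be taken to be $1/2$, or at least independent of $D$. In this section we show that neither is possible. For $N\ge3$, let $X=\{1,\dots,N\}^k$ and
$$P_{k,N}=\operatorname{conv}\big\{\big((x_i)_{i},(x_ix_j)_{i\le j}\big):x\in X\big\}.$$
The affine functions on this polytope correspond to the polynomials of degree at most two on $X$. It has dimension $k(k+3)/2$, and the polynomials $|x-y|^2$, $y\in X$, show that it has $n=N^k$ vertices.

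We will only use squares of affine functions of $x$. The idea is that, if there are few generators, their masses along hyperplanes vary smoothly with the hyperplane. A generator can help to produce a square only if that mass nearly has a double zero at the corresponding hyperplane, and this is rare unless the generator is concentrated on few points.

\begin{theorem}\label{thm:lower}
For each $k$ and all sufficiently large $N$, we have $\xc(P_{k,N})>N^{k-90}$.
\end{theorem}
\begin{proof}
Constants implied by $\lesssim$ and $O(\cdot)$ depend only on $k$. Suppose that $r=\xc(P_{k,N})\le N^{-90}n$. Put $\bar x=(1,x)$, and $z(x)=z^T\bar x$ for
$$z=(z_0,\dots,z_k)\in\Omega=[-2kN,2kN]\times[0,1]^k.$$
An affine function that is nonnegative on a polytope is a nonnegative combination of facet slacks. So Proposition \ref{prop:yan} gives nonnegative functions $f_1,\dots,f_r$ on $X$, each of sum one, such that
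\begin{equation}\label{eq:fact}
z(x)^2=\sum_{i=1}^rg_i(z)f_i(x),\qquad g_i(z)\ge0.
\end{equation}
Taking the coefficient vector of least Euclidean norm makes the $g_i$ semialgebraic, and hence measurable.

\smallskip\noindent\emph{Step 1: averages.} Let $\EE$ denote the mean over $z\in\Omega$. For a function $\Phi_i(z)$ of the pair $(i,z)$, a function $b$ on $X$ with scalar, vector or matrix values, and a function $\psi$ on $\RR$, write
$$\langle\Phi\rangle=\frac1n\,\EE\sum_ig_i(z)\Phi_i(z),\qquad [b\psi]_i(z)=\sum_{x\in X}f_i(x)\,b(x)\,\psi(z(x)).$$
We omit $b$ when it equals $1$. For each $x$ we have $|z(x)|\le3kN$, and the density of $z(x)$ is at most $1/(4kN)$, with equality on $[-1,1]$. Thus \eqref{eq:fact} gives, for $\psi\ge0$,
\begin{equation}\label{eq:avg}
\langle1\rangle\lesssim N^2,\qquad \int_{-1}^1s^2\psi(s)\,ds\le4kN\,\langle[\psi]\rangle\le\int_\RR s^2\psi(s)\,ds.
\end{equation}

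Let $e(s)=\exp(2\pi\sqrt{-1}\,s)$. We say that $\psi$ has \emph{high frequency} if $\psi(s)=\int_{|\theta|\ge1}\hat\psi(\theta)e(\theta s)\,d\theta$ with $\hat\psi$ integrable. We claim that in this case
\begin{equation}\label{eq:high}
\big\langle\|[b\psi]\|\big\rangle\lesssim N^{-43}\,\max_X\|b\|\,\|\hat\psi\|_1 .
\end{equation}
By the triangle inequality, it is enough to prove the bound $O(N^{-43})$ for $\psi(s)=e(\theta s)$ with $|\theta|\ge1$, and scalar $b$ with $|b|\le1$. Then $|[b\psi]_i|$ does not depend on $z_0$ and has period $1/|\theta|\le1$ in the other variables. Parseval's identity gives $\EE|[b\psi]_i|^2\le2^k\|f_i\|_2^2$. Since the terms in \eqref{eq:fact} are nonnegative, we also have
$$\sum_ig_i(z)^2\|f_i\|_2^2\le\sum_xz(x)^4\lesssim nN^4.$$
By Cauchy--Schwarz, $\langle|[b\psi]|\rangle\lesssim n^{-1}\sqrt{nN^4}\sqrt r\le N^{-43}$, proving the claim.

\smallskip\noindent\emph{Step 2: smoothing.} Let $\kappa(s)=\int_{-1}^1e(\theta s)\,d\theta$, a real function whose first three derivatives are bounded. The gradient and Hessian of $[\kappa]_i$ are
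$$V_i=[\bar x\,\kappa']_i,\qquad H_i=[\bar x\bar x^T\kappa'']_i .$$
The top left entry of $H_i$ is $O(1)$, and $H_i$ has Lipschitz constant $O(N^3)$. For matrices we use the operator norm.

Let $\gamma_\sigma(s)=\sigma^{-1}\exp(-\pi s^2/\sigma^2)$, whose Fourier transform is $\exp(-\pi\sigma^2\theta^2)$. Set
$$\Delta=N^{-14},\quad\Lambda=N^{-5},\quad\varphi=4\pi\Lambda^{-2}\gamma_\Lambda,\quad W_i=[\bar x\bar x^T\varphi]_i,\quad w_i=[\varphi]_i.$$
The matrix $W_i$ is positive semidefinite, with top left entry $w_i$. Expanding the Fourier transforms for $|\theta|\le1$ gives, uniformly on $\RR$,
$$\kappa'=\gamma_\Delta'+O(\Delta^2)+\psi_1,\qquad
\kappa''=\varphi-4\pi\Lambda^{-2}\gamma_\Delta+O(\Lambda^2)+\psi_2.$$
Here $\psi_1$ and $\psi_2$ have high frequency, with $\|\hat\psi_1\|_1\lesssim\Delta^{-2}=N^{28}$ and $\|\hat\psi_2\|_1\lesssim\Lambda^{-2}\Delta^{-1}=N^{24}$. Moreover, $\int s^2|\gamma_\Delta'|\lesssim\Delta$, $\int s^2\gamma_\Delta\lesssim\Delta^2$ and $\int_{-1}^1s^2\varphi\gtrsim1$. Since $\|\bar x\|\lesssim N$, estimates \eqref{eq:avg} and \eqref{eq:high} yield
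\begin{align*}
\langle\|V\|\rangle&\lesssim N\big(N^{-1}\Delta+N^2\Delta^2+N^{-15}\big)\lesssim N^{-14},\\
\langle\|H-W\|\rangle&\lesssim N^2\big(N^{-1}\Lambda^{-2}\Delta^2+N^2\Lambda^2+N^{-19}\big)\lesssim N^{-6},\\
\langle w\rangle&\gtrsim N^{-1}.
\end{align*}

Let $\lambda=N^{-4}/(2k+2)$. Call $(i,z)$ \emph{useful} if
$$w_i(z)\ge N^{-4},\qquad\|H_i(z)-W_i(z)\|\le\lambda/4,\qquad\|V_i(z)\|\le N^{-12},$$
and let $U$ be the indicator function of the useful pairs. We always have $w\le O(1)+\|H-W\|$. Considering the first of the three conditions that fails, if any, we get
$$w\lesssim N^{-4}+N^4\|H-W\|+N^{12}\|V\|+U.$$
Each of the first three terms on the right contributes $O(N^{-2})$ to $\langle w\rangle$. So, for large $N$,
\begin{equation}\label{eq:useful}
\langle U\rangle\gtrsim N^{-1}.
\end{equation}

\smallskip\noindent\emph{Step 3: each generator is seldom useful.} Fix $i$ and $0\le j\le k+1$. Let $Z$ be the set of $z$ such that $(i,z)$ is useful and $W_i(z)$ has exactly $j$ eigenvalues that are at least $\lambda$. For $z\in Z$, let $E_z$ be the span of the corresponding eigenvectors.

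We first bound $g_i$ on $Z$. The sum of the remaining eigenvalues is
$$\sum_xf_i(x)\,\varphi(z(x))\operatorname{dist}(\bar x,E_z)^2\le(k+1)\lambda=N^{-4}/2.$$
Hence the points $x$ with $\operatorname{dist}(\bar x,E_z)\le1$ contribute at least $N^{-4}/2$ to $w_i(z)$. Comparing volumes, there are $O(N^j)$ such points. At each of them, \eqref{eq:fact} gives $g_i(z)f_i(x)\varphi(z(x))\le\sup_ss^2\varphi(s)\lesssim N^5$. It follows that $g_i\lesssim N^{j+9}$ on $Z$.

We now bound the measure of $Z$. Divide $\Omega$ into equal cubes with side of order $N^{-7}$, small enough that $H_i$ varies by at most $\lambda/4$ on each. Take a cube containing a point $z^*\in Z$, and let $E=E_{z^*}$. Throughout this cube, $v^TH_iv\ge\lambda\|v\|^2/2$ for all $v\in E$. So if $z,z'\in Z$ lie in the cube and $z-z'\in E$, then
$$\tfrac\lambda2\|z-z'\|^2\le(z-z')^T\big(V_i(z)-V_i(z')\big)\le2N^{-12}\|z-z'\|,$$
and $\|z-z'\|\lesssim N^{-8}$. By Fubini's theorem along the translates of $E$, the set $Z$ occupies a fraction $O(N^{-j})$ of each cube, and therefore of $\Omega$.

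Multiplying the two bounds and summing over $j$ gives $\EE(g_iU_i)\lesssim N^9$ for each $i$. Then $\langle U\rangle\lesssim N^9r/n\le N^{-81}$, which contradicts \eqref{eq:useful} for large $N$.
\end{proof}

\section{Consequences and outlook}

\subsection{Bounds in terms of vertices and facets}

Apply Theorem \ref{thm:upper}, with $D=d+1$, to whichever of $S_P$ and its transpose has fewer rows. Together with Theorem \ref{thm:polygon}, this gives the promised improvement of \eqref{eq:GG}.

\begin{corollary}\label{cor:main}
For every $d\ge2$ there are $C_d$ and $\varepsilon_d>0$ such that every $d$-polytope $P$ with $v$ vertices and $f$ facets satisfies
$$\xcc(P)\le\xcr(P)\le\xc(P)\le C_d\min\{v,f\}^{1-\varepsilon_d}.$$
One can take $\varepsilon_2=1/2$.
\end{corollary}

For polyhedral lifts, the shape of this bound cannot be improved. Let $\alpha_d$ be the infimum of the exponents $\alpha$ such that $\xc(P)=O(v^\alpha)$ over all $d$-polytopes.

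\begin{corollary}\label{cor:exponent}
The largest extension complexity of an $n$-gon is $\Theta(\sqrt n)$. In general,
$$1-\frac{90}k\le\alpha_d<1\qquad\text{whenever } d\ge\frac{k(k+3)}2 .$$
In particular $\alpha_d\ge1-O(1/\sqrt d)$, and the bound $\xc(P)=O_d(\sqrt v)$ conjectured in \cite{KSZ} holds for $d=2$ and fails for every $d\ge16652$.
\end{corollary}
\begin{proof}
The first statement is Theorem \ref{thm:polygon} combined with Example \ref{ex:polygons}, and $\alpha_d<1$ follows from Corollary \ref{cor:main}. For the lower bound, take iterated pyramids over $P_{k,N}$ up to dimension $d$. This adds at most $d$ vertices and keeps the original slack matrix as a submatrix, so Theorem \ref{thm:lower} applies. The last claim is the case $k=181$.
\end{proof}

\subsection{Some open questions}

We have determined the worst case for polygons and the qualitative behavior of the exponent in high dimension, in both cases for polyhedral lifts. The following points are not settled by our arguments.

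\begin{enumerate}
\item What is the optimal exponent for semidefinite lifts? Our upper bounds apply to them, but the lower bounds in Corollary \ref{cor:exponent} do not. For generic polytopes, \cite{GRT} gives a lower bound of order $v^{1/4}$ on $\xcr$.
\item How quickly does $\alpha_d$ tend to one? Our $\varepsilon_d$ is effective, but for $d\ge3$ it comes from Ramsey's theorem and is far smaller than $1/\sqrt d$.
\item In which dimension does the square root bound first fail? We made no attempt to optimize the constant in Theorem \ref{thm:lower}, and we do not know whether that bound holds for $d=3$.
\end{enumerate}

\end{document}
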